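\documentclass[11pt]{article}
\usepackage[margin=25mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\cF}{\mathcal F}
\newcommand{\fr}{\mathrm F}
\newcommand{\im}{\operatorname{im}}

\title{On the quantum chromatic number of graphs\\ with almost polynomial chromatic number}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A Hadamard graph on $N$ vertices needs $N^{\Omega(1)}$ colors classically and $\log_2N$ colors in the presence of entanglement. We show that the quantum side of this separation can be lowered exponentially while the classical side remains almost polynomial. For every $\varepsilon>0$ and all large $N$, there is an $N$-vertex graph with chromatic number at least $\exp((\log N)^{1-\varepsilon})$ and quantum chromatic number at most $(\log\log N)^{O(1)}$. Consequently, there is a promise equality problem on $n$-bit inputs that requires $n^{1-\varepsilon}$ bits of deterministic communication, but is solved without error by one message of $O(\log\log n)$ bits and $O(\log n)$ shared EPR pairs.

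The graphs are orthogonality graphs of subspaces. To analyze them, we prove that dense sets of matrices contain pairs with any prescribed product, up to corrections by much smaller matrices. The corrections are then supplied recursively.
\end{abstract}

\section{Introduction}

In the \emph{graph coloring game}, two players who cannot communicate each receive a vertex of a graph $G$ and answer with a color. Equal vertices must receive equal colors, and adjacent vertices must receive different ones. Classical players can win with certainty exactly when they have at least $\chi(G)$ colors. The least number of colors that suffices for players sharing finite-dimensional entanglement is the \emph{quantum chromatic number} $\chi_Q(G)$ \cite{Avis,Cameron}.

The standard examples of a large gap are the Hadamard graphs $\varOmega_n$, with $4\mid n$, in which two vectors of $\{\pm1\}^n$ are adjacent when they are orthogonal. They satisfy $\chi_Q(\varOmega_n)=n$ \cite{BCT,Avis,MR} and $\chi(\varOmega_n)=2^{\Omega(n)}$ \cite{FR}. They also underlie the distributed Deutsch--Jozsa problem of Buhrman, Cleve and Wigderson \cite{BCW}, whose exact communication cost is $O(\log n)$ quantumly and $\Omega(n)$ classically.

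Cao, Feng, Huang, Yang and Zhang \cite{Cao} extended this exponential separation to $q$-ary Hamming graphs and generalized Hadamard graphs. Further families and exact values appear in \cite{NKZ,Luo,Zeiss,Lalonde}. In all of these separations $\chi_Q$ is at least of order $\log\chi$, because the colorings come from orthogonal representations, and a graph with an orthogonal representation in dimension $k$ has chromatic number $2^{O(k)}$ \cite{Cameron}.

Very recently, Ciardo and Mottet \cite{CM}, completing a program of Ciardo \cite{Ciardo}, proved that graphs with $\chi_Q=3$ can have arbitrarily large chromatic number. Their proof passes through a chain of PCP reductions and iterated line digraphs, and their theorem is stated without a bound on the number of vertices. This leaves two quantitative problems.
\begin{itemize}
\item Can $\chi_Q$ be far smaller than $\log\chi$ when $\chi$ is nearly as large, in terms of the number of vertices, as it is for Hadamard graphs?
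\item Can an equality problem of nearly linear classical cost be solved exactly, using entanglement, with far fewer than $\log n$ bits?
\end{itemize}

\subsection{Our Contributions}

We answer both questions affirmatively. Logarithms are natural unless a base is shown.

\bigskip
\noindent\textbf{Part I: The Separation.}

\begin{theorem}[Doubly exponential separation]\label{thm:main}
For every $\varepsilon\in(0,1)$ there is a constant $C$ such that, for all sufficiently large $N$, some graph $G$ on $N$ vertices satisfies
\[
\chi(G)\ge\exp\bigl((\log N)^{1-\varepsilon}\bigr)
\qquad\text{and}\qquad
\chi_Q(G)\le(\log\log N)^C .
\]
\end{theorem}

In the \emph{promise equality problem} of a graph (see \cite{Briet}), Alice and Bob receive vertices that are either equal or adjacent, and must decide which is the case.

\begin{corollary}\label{cor:comm}
For every $\varepsilon\in(0,1)$ and all large $n$, there is a promise equality problem on $n$-bit inputs with the following properties.
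\begin{enumerate}
\item Every deterministic protocol, with any number of rounds, uses at least $n^{1-\varepsilon}$ bits.
\item With $O_\varepsilon(\log n)$ shared EPR pairs, a single classical message of $O_\varepsilon(\log\log n)$ bits solves the problem with certainty.
\end{enumerate}
\end{corollary}

\noindent\textbf{Comparison of Bounds.}
\begin{itemize}
\item A Hadamard graph with the chromatic number in Theorem~\ref{thm:main} needs $\Omega((\log N)^{1-\varepsilon})$ quantum colors. Our bound is exponentially smaller.
\item The exponent $1-\varepsilon$ is optimal up to $\varepsilon$, since $\chi(G)\le N$.
\item Theorem~\ref{thm:main} does not contain the theorem of \cite{CM}, because our bound on $\chi_Q$ grows slowly with $N$. We do not know whether it can be made constant.
\end{itemize}

\noindent\textbf{Part II: Orthogonality Graphs of Subspaces.}

\medskip
Following Man\v cinska and Roberson \cite{MR}, a \emph{projective representation} of $G$ of dimension $D$ and ratio $K$ assigns to each vertex $x$ an orthogonal projector $p_x$ on $\C^D$ of rank $D/K$, so that $p_xp_y=0$ for adjacent $x,y$. Most of the paper is devoted to the following theorem.

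\begin{theorem}\label{thm:proj}
For every integer $k\ge1$ there is a constant $C$ such that, for all large $s$, there is a graph $G$ with
\[
\chi(G)\ge e^s,\qquad \log|V(G)|\le s^{1+1/k}\log^Cs,
\]
which has a projective representation of dimension at most $s^C$ and ratio at most $\log^Cs$.
\end{theorem}

The next lemma converts the representation into a quantum coloring.

\begin{lemma}\label{lem:convert}
Suppose that an $N$-vertex graph $G$ has a projective representation of ratio at most $K$ and dimension at most $D$, where $D\ge\max\{2,\log N\}$. Then $\chi_Q(G)=O(K^8\log^5D)$.
\end{lemma}

We outline the proof of Theorem~\ref{thm:proj}, ignoring logarithmic factors. Take as vertices integer matrices $z$ with $r$ columns and about $r$ rows, and join $z,z'$ when $z^\top z'=0$. A vertex is described by $r^2$ bits, but fixing a single column, which costs only $r$ bits, produces an independent set. So this graph has $\log\chi$ at most about $\sqrt{\log N}$.

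To pass this square-root barrier, we allow corrections of the form $\sum_jF_j^\top\beta_jF_j$. Here the $F_j$ are about $r/t$ fixed random $t\times r$ matrices, and the $\beta_j$ are $t\times t$ matrices of our choice. We show that a set of density $e^{-rt}$ contains a pair with any prescribed product up to such a correction. Each $\beta_j$ is in turn realized as a product inside a smaller copy of the same construction, which tolerates density $e^{-t^2}$. A set of density $e^{-rt}$ disables only a few of these copies, and the others suffice.

The paper is organized as follows. Section~\ref{sec:pre} collects definitions and standard tools. Section~\ref{sec:frames} studies the matrices $F_j$, and Section~\ref{sec:exact} finds pairs with a prescribed product. Section~\ref{sec:chi} proves Theorem~\ref{thm:proj}. Section~\ref{sec:quantum} proves Lemma~\ref{lem:convert}, Theorem~\ref{thm:main} and Corollary~\ref{cor:comm}. Open problems are in Section~\ref{sec:rmk}.

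\section{Preliminaries}\label{sec:pre}

\subsection{Quantum coloring for graphs}

A \emph{POVM} is a finite family of positive semidefinite matrices summing to the identity. It is a \emph{projective measurement} if its members are projectors.

\begin{definition}[\cite{Cameron}]
A \emph{quantum $c$-coloring} of $G$ assigns to each vertex $x$ a projective measurement $(Q_{x,i})_{i\in[c]}$ on a common nonzero finite-dimensional space, so that $Q_{x,i}Q_{y,i}=0$ for all $i$ and all adjacent $x,y$. The least such $c$ is $\chi_Q(G)$.
\end{definition}

By Naimark's theorem, a POVM with $c$ outcomes on a space $\mathcal L$ is the compression to $\mathcal L$ of a projective measurement on $\mathcal L\oplus\mathcal N$, where $\dim\mathcal N\le c\dim\mathcal L$.

\subsection{Matrix norms and probabilistic tools}

We write $\|\cdot\|$, $\|\cdot\|_\fr$ and $\|\cdot\|_*$ for the operator, Frobenius and nuclear norms. The singular values of $W$ are $\sigma_1(W)\ge\sigma_2(W)\ge\cdots$, and $\|W\|_{(h)}=\sum_{i\le h}\sigma_i(W)$ is the Ky Fan norm. The notation $(A;B)$ means that $A$ is stacked on top of $B$. For a vector or matrix over $\T=\mathbb R/\Z$, we let $|W|_\T$ be the largest distance of an entry from $0$.

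We use the following standard facts. For the first two see \cite{Vershynin,Meckes}, and for the third see \cite{DR}.
\begin{enumerate}
\item[(T1)] A $\lambda$-Lipschitz function of a standard Gaussian vector exceeds its mean by $a$ with probability at most $e^{-a^2/2\lambda^2}$. A standard Gaussian matrix with at most $r$ rows and columns has expected norm at most $2\sqrt r$.
\item[(T2)] Consider the uniform measure on the unit sphere of $\C^r$, or on the real $2r\times r$ matrices with orthonormal columns, with the Frobenius metric. A $1$-Lipschitz function deviates from its mean by $a$ with probability at most $2e^{-\Omega(ra^2)}$.
\item[(T3)] If balls are placed in bins independently, the indicators ``ball $j$ is in bin $b$'' are negatively associated. In particular, for decreasing events depending on disjoint sets of indicators, the probability of the intersection is at most the product of the probabilities.
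\end{enumerate}
We also use \emph{averaging}: if a subset of a product probability space $X\times Y$ has measure at least $\alpha$, then the points of $X$ whose fiber has measure at least $\alpha/2$ form a set of measure at least $\alpha/2$.

\section{Random frames}\label{sec:frames}

In this section and the next, $r$ is a sufficiently large integer, $\ell=\lceil\log r\rceil$ and $P=r^5$. Implied constants are absolute. The integers $n,t,\rho$ satisfy
\begin{equation}\label{eq:par}
t\text{ is even},\qquad r^{1/4}\le t\le r,\qquad \ell^5r/t\le n\le r/10,\qquad \rho=\lfloor t/\ell^3\rfloor .
\end{equation}
We also allow the \emph{empty case} $n=\rho=0$, in which all statements about the matrices $F_j$ and $\beta_j$ below are omitted.

For $j\in[n]$, let $\Gamma_j$ be a $t\times r$ matrix with $N(0,1/t)$ entries. Obtain $F_j$ by rounding the entries of $P\Gamma_j$ down and adding a uniform bit to each entry. All choices are independent. Put $\bar F_j=F_j/P$, so that $\|\bar F_j-\Gamma_j\|\le r^{-4}$. Call $J\subseteq[n]$ \emph{large} if $|J|\ge n/2$, and for $t\times t$ matrices $\beta_j$ write
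\[
\cF_J(\beta)=\sum_{j\in J}F_j^\top\beta_jF_j .
\]
With probability $1-o(1)$,
\begin{equation}\label{eq:norm}
\Bigl\|\sum_{j\in S}F_j^\top F_j\Bigr\|\le\frac{10P^2r}{t}
\qquad\text{for all }S\subseteq[n]\text{ with }|S|\le r/t .
\end{equation}
Indeed, by (T1) the stack of the $\Gamma_j$, $j\in S$, has norm at most $3\sqrt{r/t}$ except with probability $e^{-r/2}$, and there are at most $2^n$ sets $S$. In particular, all entries of the $F_j$ are at most $r^6$ in absolute value.

\subsection{Correcting errors of low rank}

The following lemma rests on a nuclear-norm analogue of the $\ell_1$ restricted isometry property of expanders \cite{Berinde}. Related maps were studied in \cite{KOH}. The last step of the proof is the usual splitting argument of compressed sensing, as in \cite{RFP}.

\begin{lemma}\label{lem:repair}
With probability $1-o(1)$ the following holds. For every large $J$ and every real $r\times r$ matrix $E$ of rank at most $\rho$, there are real matrices $\beta_j$ with $\|\beta_j\|\le\|E\|$ and
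\[
\Bigl\|E-\frac{\cF_J(\beta)}{|J|P^2}\Bigr\|\le\frac{\|E\|}{30}.
\]
\end{lemma}

\begin{proof}
Put $h_0=\lfloor t/\ell^2\rfloor$. We first show that, with probability $1-o(1)$, every $r\times h$ matrix $U$ with orthonormal columns and $h\le h_0$ satisfies
\begin{equation}\label{eq:sing}
\frac1n\sum_{j}\sum_{i\le h}\bigl(\sigma_i(\bar F_jU)-1\bigr)^2\le\frac h\ell .
\end{equation}
Let $\phi(U)^2$ be the left side with $\Gamma_j$ in place of $\bar F_j$. The inner sum is the squared Frobenius distance from $\Gamma_jU$ to the matrices with orthonormal columns. So $\phi(U)$ is an $(nt)^{-1/2}$-Lipschitz function of standard Gaussians. Moreover,
\[
\E\phi(U)^2\le\E\|U^\top\Gamma_1^\top\Gamma_1U-I\|_\fr^2=h(h+1)/t\le2h/\ell^2 .
\]
By (T1), $\phi(U)\le\frac12\sqrt{h/\ell}$ except with probability $e^{-\Omega(rh\ell^4)}$. A union bound over $h$ and over an $r^{-2}$-net of size $e^{O(rh\ell)}$, together with \eqref{eq:norm}, proves \eqref{eq:sing}.

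Next let $W=\sum_{i\le h_0}\lambda_iu_iv_i^\top$ be a singular value decomposition, with the $\lambda_i$ decreasing and summing to $1$. Put $\delta=10^{-3}$ and $\tilde F_j=(\bar F_j;\delta I_r)$. Apply the Gram--Schmidt process to $\tilde F_ju_1,\tilde F_ju_2,\dots$, obtaining orthonormal vectors $q_{ji}$ and diagonal coefficients $a_{ji}=\langle\tilde F_ju_i,q_{ji}\rangle>0$. Write $U_h=(u_1,\dots,u_h)$ and $\psi(x)=x-1-\log x$. Since $a\ge1+\log a$, and since $\prod_{i\le h}a_{ji}^2$ is the Gram determinant,
\[
\sum_{i\le h}\|\tilde F_ju_i-q_{ji}\|^2
\le\sum_{i\le h}\bigl(\|\tilde F_ju_i\|^2-1-\log a_{ji}^2\bigr)
=\sum_{i\le h}\psi\bigl(\sigma_i(\bar F_jU_h)^2+\delta^2\bigr).
\]
We have $\psi(\sigma^2+\delta^2)\le\delta^2+O((\sigma-1)^2)$ for $\sigma\ge0$. By \eqref{eq:sing}, the average over $j$ of the right side is therefore at most $4\delta^2h$, for every $h\le h_0$. Summation by parts and the triangle inequality give
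\[
\frac1n\sum_j\sum_i\lambda_i\|(\bar F_ju_i;0)-q_{ji}\|^2\le(3\delta)^2 .
\]
The same holds for the $v_i$, with orthonormal vectors $q'_{ji}$. Using $\|AB^\top\|_*\le\|A\|_\fr\|B\|_\fr$, we see that the nuclear distance between $\bar F_jW\bar F_j^\top$, padded with zeros, and $\sum_i\lambda_iq_{ji}q_{ji}'^\top$ is on average at most $6\delta+9\delta^2\le7\delta$. Hence, for all $W$ of rank at most $h_0$ and all large $J$,
\begin{equation}\label{eq:rip}
\frac1{|J|}\sum_{j\in J}\Bigl|\,\|\bar F_jW\bar F_j^\top\|_{(\rho)}-\|W\|_{(\rho)}\Bigr|\le14\delta\|W\|_* .
\end{equation}

Now split the singular value decomposition of an arbitrary $W$ into consecutive groups of $h_0$ terms, $W=W_1+W_2+\cdots$. For $a\ge2$ we have $\|W_a\|_{(\rho)}\le(\rho/h_0)\|W_{a-1}\|_*$. Applying \eqref{eq:rip} to each $W_a$ yields
\[
\frac1{|J|}\sum_{j\in J}\|\bar F_jW\bar F_j^\top\|_{(\rho)}\ge\|W\|_{(\rho)}-(\rho/h_0+14\delta)\|W\|_* .
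\]
We may assume $\|E\|=1$. It follows that, for every $W$,
\[
\langle W,E\rangle\le\|W\|_{(\rho)}\le\frac1{|J|}\sum_{j\in J}\|\bar F_jW\bar F_j^\top\|_*+\frac{\|W\|_*}{30}.
\]
The right side is the support function of the compact convex set
\[
\bigl\{\cF_J(\beta)/(|J|P^2)+E':\ \|\beta_j\|\le1,\ \|E'\|\le1/30\bigr\}.
\]
This set therefore contains $E$.
\end{proof}

\subsection{Short integer solutions}

Exact orthogonality also requires us to rule out arithmetic obstructions. Put
\[
d=r(\rho+1)\le r^2,\qquad R=r\ell^4,\qquad M=\lceil\exp(\ell^{5/2})\rceil .
\]
Let $\gamma$ be the law of the sum of $d$ uniform elements of $[M]$ and one uniform bit, all independent. We also write $\gamma$ for the law of a matrix with independent entries of this kind. For integer $R\times r$ matrices $\kappa,\kappa'$, define a linear map on integer matrices by
\[
\Phi(u,\beta,\beta')=\bigl(\kappa^\top u+\cF_J(\beta),\ \kappa'^\top u+\cF_J(\beta')\bigr).
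\]
Here $u$ is $R\times r$, and there are at most $r^4$ scalar variables in total. A \emph{matrix unit} is an $r\times r$ matrix with one entry $1$ and all other entries $0$.

\begin{lemma}\label{lem:short}
With probability $1-o(1)$ the $F_j$ have the following property for every large $J$. If $\kappa,\kappa'\sim\gamma$ are independent, then with probability at least $1-e^{-d\ell^3}$, for every matrix unit $e$ the equation $\Phi v=(e,0)$ has an integer solution with entries of absolute value $e^{O(\ell^2)}$.
\end{lemma}

\begin{proof}
For $W,W'\in\T^{r\times r}$ and $Z=(W;W')$, the dual map is
\[
\Phi^\top Z=\bigl(\kappa W+\kappa'W',\ (F_jWF_j^\top)_{j\in J},\ (F_jW'F_j^\top)_{j\in J}\bigr).
\]
We show that, with the stated probabilities,
\begin{equation}\label{eq:dual}
|Z|_\T\ge1/8\quad\Longrightarrow\quad|\Phi^\top Z|_\T\ge1/B,
\end{equation}
where $B=\lceil e^{C_0\ell^2}\rceil$ for a large absolute constant $C_0$.

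We use dissociated sets, as in inverse Littlewood--Offord theory \cite{TV}. A list of vectors over $\T$ is \emph{$\epsilon$-dissociated} if every nontrivial combination with coefficients in $\{0,\pm1\}$ has $|\cdot|_\T>\epsilon$. Let $h(Z,\epsilon)$ be the largest number of $\epsilon$-dissociated rows of a matrix $Z$. We need two facts.
\begin{enumerate}
\item[(D1)] Every row of $Z$ is within $\epsilon$ of a $\{0,\pm1\}$-combination of $h(Z,\epsilon)$ fixed rows. This follows from maximality.
\item[(D2)] If $v$ is a fixed integer vector plus a uniform $0/1$ vector, then $v^\top Z$ is within $\epsilon/2$ of a given vector with probability at most $2^{-h(Z,\epsilon)}$. Indeed, given the other bits, at most one choice of the bits on the dissociated rows works.
\end{enumerate}

Put $\epsilon_i=r^{-20i}/10$. If $|Z|_\T\ge1/8$, then $1\le h(Z,\epsilon_i)\le2r$ for all $i\ge0$. So for some $i\le2\ell$ and $1\le h\le 2r$, the matrix $Z$ lies in the class
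\[
\mathcal Z_{i,h}=\{Z:\ h(Z,\epsilon_i)=h,\ h(Z,\epsilon_{i+1})\le2h\}.
\]
Apply (D1) at precision $\epsilon_{i+1}$, and round the at most $2h$ generating rows to precision $\epsilon_{i+1}/(2h)$. This shows that $\mathcal Z_{i,h}$ contains a $4\epsilon_{i+1}$-net of size $e^{O(rh\ell^2)}$. Fix these nets, and write $\epsilon=\epsilon_i$.

\medskip
\noindent\textbf{Case 1: $h\le\rho$.} Let $Z$ be a net point. One of its halves, say $W$, has $h_1=\lceil h/2\rceil$ rows that are $\epsilon$-dissociated. Put $h_2=\lceil h_1/4\rceil$, fix $j$, and condition on $\Gamma_j$.

Expose the first $t/2$ rows of $F_jW$ in turn. Select a row if it is farther than $\epsilon/2$ from every $\{0,\pm1\}$-combination of the rows selected earlier. While fewer than $h_2$ rows have been selected, (D2) bounds the probability of rejecting the next one by $3^{h_1/4}2^{-h_1}\le2^{-h_1/2}$. So, except with probability $t^{h_2}2^{-th_1/8}$, we obtain an $h_2\times r$ submatrix $W_0$ of $F_jW$ whose rows are $\epsilon/2$-dissociated.

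Let $\epsilon'=\epsilon/(4r)$ and $h_3=h(W_0^\top,\epsilon')$, and choose $h_3$ columns as in (D1). If a nontrivial $\{0,\pm1\}$-combination of the rows of $W_0$ were at most $\epsilon'$ in these columns, it would be at most $(h_2+h_3)\epsilon'\le\epsilon/2$ in all columns, which is impossible. Thus the $2^{h_2}$ subset sums of the rows give points of $\T^{h_3}$ at mutual distance greater than $\epsilon'$. Hence $2^{h_2}\le\lceil1/\epsilon'\rceil^{h_3}$, and $h_3=\Omega(h/\ell^2)$. Applying (D2) to $W_0^\top$ and each of the remaining $t/2$ rows of $F_j$, we get
\[
\Pr\bigl[|F_jWF_j^\top|_\T\le\epsilon'/2\bigr]\le t^{h_2}2^{-th_1/8}+2^{-h_3t/2}\le e^{-\Omega(th/\ell^2)}.
\]
The probability that this happens for at least $n/2$ indices $j$ is at most $2^ne^{-\Omega(nth/\ell^2)}\le e^{-\Omega(rh\ell^3)}$. By a union bound, with probability $1-o(1)$, for every net point in this case each large $J$ contains an index where it does not happen. Moving $Z$ by $4\epsilon_{i+1}$ changes $F_jWF_j^\top$ by at most $4r^{14}\epsilon_{i+1}\le\epsilon'/4$. This proves \eqref{eq:dual} in Case 1, for all $\kappa,\kappa'$.

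\medskip
\noindent\textbf{Case 2: $h>\rho$.} Write the $R\times2r$ matrix $(\kappa,\kappa')$ as $\kappa_0+\kappa_1$, where $\kappa_1$ consists of the uniform bits in the definition of $\gamma$. Condition on $\kappa_0$, and take a maximal set $I$ of its rows having distinct subset sums. Then $2^{|I|}\le(RdM+1)^{2r}$, so $|I|\le R/2$. For each $a\notin I$ there is a $\{0,\pm1\}$-vector $c_a$, supported on $I\cup\{a\}$ and equal to $1$ at $a$, with $c_a^\top\kappa_0=0$.

Given the rows of $\kappa_1$ in $I$, the vectors $c_a^\top(\kappa,\kappa')=c_a^\top\kappa_1$ are independent and have the form required in (D2). Their entries are at most $R$ in absolute value. For a net point $Z$, some $a$ satisfies $|c_a^\top\kappa_1Z|_\T>\epsilon/2$, except with probability $2^{-hR/2}$. Summing over all net points with $h\ge\rho+1$ gives a failure probability of at most $e^{-d\ell^3}$. Moving $Z$ by $4\epsilon_{i+1}$ changes $c_a^\top\kappa_1Z$ by at most $8rR\epsilon_{i+1}\le\epsilon/4$. So every $Z\in\mathcal Z_{i,h}$ has $|(\kappa,\kappa')Z|_\T\ge\epsilon/(4R)$. This completes the proof of \eqref{eq:dual}.

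\medskip
Finally, let $v$ have independent entries distributed as $\operatorname{Bin}(2B^3,\frac12)-B^3$, and let $p$ be the law of $\Phi v$. Its Fourier transform $\hat p(Z)$ is the product of $\cos^{2B^3}(\pi\theta)$ over the entries $\theta$ of $\Phi^\top Z$. It is nonnegative, and by \eqref{eq:dual} it is at most $e^{-B}$ when $|Z|_\T\ge1/8$. Therefore
\[
p(e,0)=\int\hat p(Z)\cos(2\pi\langle W,e\rangle)\,dZ\ge\tfrac12p(0,0)-2e^{-B}\ge\tfrac12(2B^3+1)^{-r^4}-2e^{-B}>0 .
\]
Hence there is a solution with entries at most $B^3$.
\end{proof}

From now on we fix matrices $F_j$ satisfying \eqref{eq:norm} and the conclusions of Lemmas~\ref{lem:repair} and~\ref{lem:short}.

\section{Matrix products in dense sets}\label{sec:exact}

We now solve the equation $z^\top z'+\cF_J(\beta)=Y$ with $z,z'$ in an arbitrary dense set. The matrices $z$ consist of many coarse blocks, each of which halves the error, and two fine blocks, which remove the error that remains.

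\subsection{Coarse and fine blocks}

Let $\mu_0$ be the law of $PU$ rounded down entrywise, where $U$ is a uniform real $2r\times r$ matrix with orthonormal columns.

\begin{lemma}\label{lem:coarse}
Let $\mu_0(A),\mu_0(A')\ge e^{-a}$ with $a\ge1$, and let $Y$ be a real $r\times r$ matrix with $\|Y\|\le1$. Then there are $z\in A$ and $z'\in A'$ such that $E=Y-P^{-2}z^\top z'$ satisfies $\|E\|\le3$ and $\|E\|_\fr^2=O(a/r)$.
\end{lemma}

\begin{proof}
Apply (T2) to the distance from the set of those $U$ that are rounded into $A$. At least $9/10$ of all $U$ are at distance $O(\sqrt{a/r})$ from this set, and likewise for $A'$. For a uniform orthogonal matrix $O$ of order $2r$, both $U=O(I;0)$ and $U'=O(Y;\sqrt{I-Y^\top Y})$ are uniform, and $U^\top U'=Y$. Choose $O$ for which both are close to the respective sets, move them into those sets, and round.
\end{proof}

Fix a large $J$. Let $p_\kappa$ be the law of $\kappa^\top u+\cF_J(\beta)$, where $u$ and the $\beta_j$ are independent with law $\gamma$. Let $\mathcal R$ be the set of possible values of $\cF_J(\beta)$, which is closed under transposition. Let $\mathcal Q$ be the set of integer $r\times r$ matrices with entries in $[-r^{17},r^{17}]$. For a set $U$ of integer $R\times r$ matrices, call $\xi$ an \emph{interior point} of $(U,\kappa)$ if
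\[
\xi+e\in\kappa^\top U+\mathcal R\quad\text{for at least $9/10$ of all }e\in\mathcal Q .
\]
The next lemma is a leftover hash lemma over the integers; compare \cite{AGHS}.

\begin{lemma}\label{lem:fine}
Let $\gamma(U)\ge e^{-d}$. For all $\kappa$ outside an exceptional set of $\gamma$-measure at most $e^{-d}$, the interior points of $(U,\kappa)$ have $p_\kappa$-measure at least $\gamma(U)/2$.
\end{lemma}

\begin{proof}
Define $g_\kappa(\xi)=\Pr[u\in U,\ \kappa^\top u+\cF_J(\beta)=\xi]$. Then $g_\kappa\le p_\kappa$ and $\|g_\kappa\|_1=\gamma(U)$, where $\|\cdot\|_1$ is the $\ell^1$ norm. Fix a matrix unit $e$, let $\tau$ be translation by $e$, and put
\[
m=r^{50},\qquad \Theta=m^{-2}\sum_{a,b\in[m]}\tau^{a-b},\qquad T=(1-\Theta)^d .
\]
The operator $T$ is self-adjoint and has norm at most $2^d$ on $\ell^1$ and on $\ell^\infty$.

Let $\phi_\kappa=T\operatorname{sgn}(Tg_\kappa)$, so that
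\[
\|Tg_\kappa\|_1=\E_{u,\beta}\bigl[1_U(u)\,\phi_\kappa(\kappa^\top u+\cF_J(\beta))\bigr].
\]
Let $p_{\kappa,\kappa'}$ be the image of $\gamma$ under $\Phi$. Averaging over $\kappa$ and applying Cauchy--Schwarz in $u$ gives
\[
\bigl(\E_\kappa\|Tg_\kappa\|_1\bigr)^2
\le\E_{\kappa,\kappa'}\sum_{\xi,\xi'}p_{\kappa,\kappa'}(\xi,\xi')\phi_\kappa(\xi)\phi_{\kappa'}(\xi')
\le2^d\,\E_{\kappa,\kappa'}\|(T\otimes1)p_{\kappa,\kappa'}\|_1 .
\]
Suppose that $\Phi v=(e,0)$ with $v$ as in Lemma~\ref{lem:short}, and define $\Theta_v$ using translation by $v$. Then $(T\otimes1)p_{\kappa,\kappa'}$ is the image of $(1-\Theta_v)^d\gamma$ under $\Phi$. The measure $\gamma$ has $d$ convolution factors equal to the uniform measure $\upsilon$ on a box of side $M$. Hence
\[
\|(T\otimes1)p_{\kappa,\kappa'}\|_1\le\|(1-\Theta_v)\upsilon\|_1^d\le(2m\|v\|_1/M)^d\le e^{-\ell d}.
\]
The other pairs $\kappa,\kappa'$ have probability at most $e^{-d\ell^3}$, and for them the norm is at most $2^d$. It follows that $\E_\kappa\|Tg_\kappa\|_1\le e^{-3d}$. By Markov's inequality, outside a set of $\kappa$ of measure $e^{-d}$, we have $\|Tg_\kappa\|_1\le e^{-d/2}\gamma(U)$ for all $r^2$ matrix units.

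Regard $(1-\tau)(1-T)$ as a Laurent polynomial in $\tau$. It has at most $3md$ terms. On the unit circle we have $0\le\Theta\le1$, $|1-T|\le d\Theta$ and $|1-\tau|\Theta\le2/m$. By Parseval's identity and Cauchy--Schwarz, the absolute values of its coefficients sum to at most $\sqrt{3md}\cdot2d/m\le4r^{-22}$. So a nonexceptional $\kappa$ satisfies $\|(1-\tau)g_\kappa\|_1\le5r^{-22}\gamma(U)$.

Every $e\in\mathcal Q$ is a sum of at most $r^{19}$ signed matrix units. Therefore
\[
\sum_\xi g_\kappa(\xi)\Pr_{e\in\mathcal Q}[g_\kappa(\xi+e)=0]\le\E_{e\in\mathcal Q}\|g_\kappa-g_\kappa(\cdot+e)\|_1\le5r^{-3}\gamma(U).
\]
Thus interior points carry at least half of the mass of $g_\kappa$, and $g_\kappa\le p_\kappa$ finishes the proof.
\end{proof}

\subsection{Prescribing the product exactly}

Let $L$ be an integer with $\ell^3\le L\le\sqrt r$, and put $w_i=2^ir^4$ and $\Lambda=w_LP^2$. Let $\mathcal Z$ be the finite probability space of the matrices
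\[
z=(\sqrt{w_1}\,z_1;\ \dots;\ \sqrt{w_L}\,z_L;\ u_1;\ u_2),
\]
where the $z_i$ have law $\mu_0$, the $R\times r$ matrices $u_1,u_2$ have law $\gamma$, and all are independent. Each $z$ is injective and has $(2L+2\ell^4)r$ rows. Moreover,
\begin{equation}\label{eq:Z}
\|z\|^2\le3\Lambda,\qquad \log|\mathcal Z|=O\bigl(r^2(L\ell+\ell^7)\bigr).
\end{equation}

\begin{lemma}\label{lem:top}
Let $J$ be large, let $A\subseteq\mathcal Z$ have measure at least $e^{-d/\ell}$, and let $Y\in\Z^{r\times r}$ satisfy $\|Y\|\le\Lambda/2$. Then there are $z,z'\in A$ and integer matrices $\beta_j$ with
\[
z^\top z'+\cF_J(\beta)=Y,\qquad \|\beta_j\|\le\frac{13\Lambda}{nP^2}.
\]
\end{lemma}

\begin{proof}
Put $\alpha=e^{-d/\ell}$ and abbreviate $\zeta=(z_1,\dots,z_L)$. We look for points of the form $z=(\zeta,\kappa',u)$ and $z'=(\zeta',u',\kappa)$, so that
\[
z^\top z'=\sum_iw_iz_i^\top z_i'+\kappa'^\top u'+(\kappa^\top u)^\top .
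\]

\noindent\textbf{Step 1: choosing $\kappa$ and $\kappa'$.} Choose them independently with law $\gamma$, and put
\[
U(\zeta)=\{u:(\zeta,\kappa',u)\in A\},\qquad U'(\zeta')=\{u':(\zeta',u',\kappa)\in A\}.
\]
Call such a fiber \emph{heavy} if it has measure at least $\alpha/2$. By averaging, with probability at least $\alpha^2/16$, the $\zeta$ with heavy $U(\zeta)$ and the $\zeta'$ with heavy $U'(\zeta')$ both have measure at least $\alpha/4$.

The set $U(\zeta)$ does not depend on $\kappa$. By Lemma~\ref{lem:fine}, the expected measure of those $\zeta$ for which $U(\zeta)$ is heavy and $\kappa$ is exceptional for $U(\zeta)$ is at most $e^{-d}$. The same holds for $U'(\zeta')$ and $\kappa'$. Since $16e^{-d}/\alpha<\alpha^2/16$, we can fix $\kappa,\kappa'$ so that on each side the heavy, nonexceptional fibers have measure at least $\alpha/8$.

Averaging over $\xi\sim p_\kappa$, we find a single $\xi$ that is an interior point of $(U(\zeta),\kappa)$ for all $\zeta$ in a set $A_1$ of measure at least $\alpha^2/32$. Similarly we find $\xi'$ and $A_1'$ for $(U'(\zeta'),\kappa')$. Both $\xi$ and $\xi'$ have norm $e^{O(\ell^{5/2})}=o(\Lambda)$. So $Y_L=Y-\xi^\top-\xi'$ has norm at most $w_LP^2$.

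\medskip
\noindent\textbf{Step 2: the coarse blocks.} We choose $\zeta\in A_1$ and $\zeta'\in A_1'$ one coordinate at a time, for $i=L,\dots,1$. We maintain an integer matrix $Y_i$ with $\|Y_i\|\le w_iP^2$. At each stage we allow only those values of $z_i$ and $z_i'$ that leave a fiber of at least half the current measure. By averaging, the allowed values on each side have measure at least $2^{-L}\alpha^2/32\ge e^{-3d/\ell}$.

Lemma~\ref{lem:coarse} provides allowed values with
\[
Y_i-w_iz_i^\top z_i'=w_iP^2E,\qquad\|E\|\le3,\qquad\|E\|_\fr^2=O((\rho+1)/\ell).
\]
Thus $\sigma_{\rho+1}(E)=o(1)$. Apply Lemma~\ref{lem:repair} to the best rank-$\rho$ approximation of $E$, multiply the resulting coefficients by $w_i/|J|$, and round them to integer matrices $\beta_j^{(i)}$. These have norm at most $6w_i/n+t$. By \eqref{eq:norm}, the rounding changes $\cF_J$ by at most $10nrP^2=o(w_iP^2)$. Hence
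\[
Y_{i-1}=Y_i-w_iz_i^\top z_i'-\cF_J(\beta^{(i)})
\]
has norm at most $(\frac1{10}+o(1))w_iP^2\le w_{i-1}P^2$. At the end, $\|Y_0\|\le r^{14}$.

\medskip
\noindent\textbf{Step 3: the fine blocks.} If $e$ is uniform in $\mathcal Q$, then $Y_0-e^\top$ is within total variation distance $1/r$ of the uniform distribution on $\mathcal Q$. Since $\xi$ and $\xi'$ are interior points, some $e$ satisfies both
\[
\xi+e\in\kappa^\top U(\zeta)+\mathcal R,\qquad \xi'+Y_0-e^\top\in\kappa'^\top U'(\zeta')+\mathcal R .
\]
Transpose the first relation and add the second. We obtain $u\in U(\zeta)$ and $u'\in U'(\zeta')$ with
\[
\xi^\top+\xi'+Y_0\in(\kappa^\top u)^\top+\kappa'^\top u'+\mathcal R+\mathcal R .
\]
Together with the definitions of $Y_L,\dots,Y_0$, this is the required equation. The total coefficient of index $j$ has norm at most $\sum_i(6w_i/n+t)+2t(dM+1)\le13w_L/n$.
\end{proof}

\section{Chromatic number of the orthogonality graphs}\label{sec:chi}

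\subsection{Dense subsets of a product}

We shall combine many copies of a smaller construction, arranged in pairs. A dense set may fix a few coordinates completely. It may also impose a checksum, so that no coordinate can be changed on its own. The next lemma handles the first difficulty by leaving a few pairs unchanged, and the second by giving up control of one coordinate in some other pairs. It is related to the thickness lemma of Raz and McKenzie \cite{RM}, and its final step uses the trimming idea of Zhu \cite{Zhu}.

For $S\subseteq[n]$ write $\bar S=S\times\{0,1\}$.

\begin{lemma}\label{lem:product}
There is an absolute constant $C_1$ with the following property. Let $X$ and $\mathcal Z$ be finite probability spaces. Let $(\to_\beta)_{\beta\in\mathcal B}$ be finitely many relations on $X$ such that, for each $\beta$, every set of measure at least $e^{-s'}$ contains points $x\to_\beta y$. Suppose that $s\ge n\ge3$, that $m\ge1$, and that
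\[
s'\ge\log|\mathcal B|+C_1\bigl(n+(s/m)\log n\bigr).
\]
Let $A\subseteq\mathcal Z\times X^{[n]\times\{0,1\}}$ have measure at least $e^{-s}$. Then there exist
\begin{itemize}
\item disjoint sets $S,O\subseteq[n]$ with $|S|\le m$ and $|O|\le n/4$,
\item a set $I$ obtained from $[n]\times\{0,1\}$ by deleting one coordinate from each pair in $O$, and
\item a set $A_0\subseteq\mathcal Z$ of measure at least $e^{-3s}$,
\end{itemize}
such that the following holds. For all $z,z'\in A_0$ and all choices of $\beta_i\in\mathcal B$, there are $(z,x),(z',y)\in A$ with $x_i=y_i$ for $i\in\bar S$ and $x_i\to_{\beta_i}y_i$ for $i\in I\setminus\bar S$.
\end{lemma}

\begin{proof}
Let $\nu$ be the product measure conditioned on $A$. For a set $I$ of coordinates, let $f_I$ be the density of the $\nu$-marginal of $(z,x_I)$ with respect to the product measure. At a given point of $A$, put
\[
\Delta(I)=\log f_I,\qquad \delta_i(I)=\Delta(I\cup\{i\})-\Delta(I\setminus\{i\}),\qquad u=10n .
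\]
For $I\subseteq I'$ and $i\notin I'$, each of
\[
\frac1{f_I},\qquad\frac{f_I}{f_{I\cup\{i\}}},\qquad\frac{f_{I\cup\{i\}}\,f_{I'}}{f_I\,f_{I'\cup\{i\}}}
\]
has $\nu$-expectation at most $1$. For the last ratio, integrate over $x_i$ first. There are at most $6n9^n$ such ratios. By Markov's inequality, on a set of $\nu$-measure at least $1/2$ we have
\begin{equation}\label{eq:typ}
-u\le\Delta(I)\le s,\qquad -u\le\delta_i(I)\le\delta_i(I')+u\qquad\text{for all $i$ and all }I\subseteq I'.
\end{equation}

Fix a point satisfying \eqref{eq:typ}. Put $g=\lceil\log_2(16n)\rceil$, $q=8g$ and $\lambda=(s+u)/m$. Choose $(c_j,\sigma_j)\in[q]\times\{0,1\}$ independently and uniformly for $j\in[n]$, and let $I_c$ be the complement of $\{(j,\sigma_j):c_j=c\}$. Define $\Psi(S)=\E\Delta(I_1\cup\bar S)$, and choose $S$ maximizing $\Psi(S)-\lambda|S|$. Comparison with the empty set gives $|S|\le m$. For $j\notin S$, maximality gives
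\[
\lambda\ge\Psi(S\cup\{j\})-\Psi(S)=\frac1{2q}\sum_{\sigma\in\{0,1\}}\E\,\delta_{(j,\sigma)}\bigl(I_1\cup\overline{S\cup\{j\}}\bigr).
\]
Put $\theta=4q\lambda+3u$. Since $\delta_i\ge-u$, Markov's inequality shows that for each $i\notin\bar S$ and each $c$, the event
\[
\delta_i(I')>\theta\quad\text{for every }I'\supseteq I_c\cup\bar S
\]
has probability at most $1/2$. This event is decreasing in the complement of $I_c$. By (T3), it holds for all $c\le g$ with probability at most $1/(16n)$. Also, with probability at least $1/2$, at most $n/4$ indices $j$ have $c_j\le g$. Hence, for some outcome, the sets
\[
O=\{j\notin S:c_j\le g\},\qquad I=(I_1\cap\dots\cap I_g)\cup\bar S
\]
satisfy $|O|\le n/4$ and, by \eqref{eq:typ},
\begin{equation}\label{eq:thick}
0<f_I\le e^{\theta+u}f_{I\setminus\{i\}}\qquad\text{for all }i\in I\setminus\bar S .
\end{equation}

There are at most $4^n$ possibilities for $(S,I)$. Fix one for which the set $\mathcal P_0$ of points $(z,x_I)$ with $f_I>0$ that satisfy \eqref{eq:thick} has $\nu$-measure at least $4^{-n}/2$. Every point of $\mathcal P_0$ extends to a point of $A$.

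List $I\setminus\bar S$ as $i_1,\dots,i_h$. Let $\mathcal P_a$ consist of those points of $\mathcal P_{a-1}$ for which, for every $\beta$, the value $y$ in coordinate $i_a$ can be replaced by some $x\to_\beta y$ without leaving $\mathcal P_{a-1}$. On a line in direction $i_a$, the points that fail for a given $\beta$ contain no pair $x\to_\beta y$, so they have measure less than $e^{-s'}$ in that line. By \eqref{eq:thick},
\[
\nu(\mathcal P_{a-1}\setminus\mathcal P_a)\le|\mathcal B|e^{\theta+u-s'}\le\frac{4^{-n-1}}{2n}
\]
if $C_1$ is large enough. So $\nu(\mathcal P_h)\ge4^{-n-1}$, and $\mathcal P_h$ has product measure at least $e^{-s}4^{-n-1}\ge e^{-3s}$.

Choose $y_I$ for which $A_0=\{z:(z,y_I)\in\mathcal P_h\}$ has measure at least $e^{-3s}$. Given $z,z'\in A_0$, start from $(z,y_I)$ and change the coordinates $i_h,\dots,i_1$ in this order, according to the prescribed relations. This ends at a point $(z,x_I)\in\mathcal P_0$. Extending $(z,x_I)$ and $(z',y_I)$ to points of $A$ completes the proof.
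\end{proof}

\subsection{The recursive construction}

\begin{definition}
Let $b,H$ be positive integers. An \emph{$(s,b,H)$-family} with \emph{overhead} $K\in\mathbb N$ and \emph{multiplicity} $D$ is a finite probability space $X$ together with real matrices $(V_x)_{x\in X}$ of a common size, with $bD$ columns and at most $KbD$ rows, such that:
\begin{enumerate}
\item $V_x^\top V_x=KH\cdot I$ for every $x$;
\item for every $\beta\in\Z^{b\times b}$ with $\|\beta\|\le H$, every subset of $X$ of measure at least $e^{-s}$ contains $x,y$ with $V_x^\top V_y=\beta\otimes I_D$.
\end{enumerate}
\end{definition}

\begin{lemma}\label{lem:rec}
For all integers $k,c\ge1$ there is a constant $C$ with the following property. For all large $s$, all $b\le\sqrt s$ and all $H\le\exp(\log^cs)$, there is an $(s,b,H)$-family with
\[
\log|X|\le s^{1+1/k}\log^Cs,\qquad K\le\log^Cs,\qquad D\le s^C .
\]
\end{lemma}

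\begin{proof}
We use induction on $k$, for all $c$ at once. Constants in this proof may depend on $k$ and $c$. We apply Section~\ref{sec:exact} with $L=\lceil\log^{c+3}s\rceil$ and with a multiple $r$ of $b$ chosen below. In particular $\Lambda\ge4H$.

We first construct a probability space $X_1$ and injective matrices $W_x$, with $rD_1$ columns and at most $K_1rD_1$ rows, such that
\[
\log|X_1|\le s^{1+1/k}\log^{O(1)}s,\qquad K_1=\log^{O(1)}s,\qquad D_1=s^{O(1)},\qquad\|W_x\|^2\le K_1\Lambda,
\]
where $K_1$ is an integer, and such that the following holds.
\begin{enumerate}
\item[($*$)] For every $Y\in\Z^{r\times r}$ with $\|Y\|\le\Lambda/4$, every subset of $X_1$ of measure at least $e^{-2s}$ contains $x,y$ with $W_x^\top W_y=Y\otimes I_{D_1}$.
\end{enumerate}

\noindent\textbf{Case 1: $k=1$.} Take $r\in[s\log^2s,2s\log^2s]$ and use the empty case $n=\rho=0$. Then $d/\ell=r/\ell\ge2s$. By Lemma~\ref{lem:top} and \eqref{eq:Z}, we may take $X_1=\mathcal Z$ and $W_z=z$.

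\medskip
\noindent\textbf{Case 2: $k\ge2$.} Let $C'$ be the constant for $(k-1,c+4)$. Choose $r$ between $s^{(k+1)/(2k)}\log^6s$ and twice this number, and put
\begin{gather*}
t=2\lceil s^{(k-1)/(2k)}\rceil,\qquad T=\lceil\log^{2C'+6}s\rceil,\qquad n=\lceil Tr/t\rceil,\\
H'=\Bigl\lceil\frac{13\Lambda}{nP^2}\Bigr\rceil\le\frac{14\Lambda}{nP^2},\qquad s'=t^2T\log^{c+8}s .
\end{gather*}
For large $s$, the conditions \eqref{eq:par} hold and $d/\ell\ge rt/\ell^4\ge6s$. We also have $\sqrt s\le s'\le s$, $t\le\sqrt{s'}$ and $H'\le\exp(\log^{c+4}s')$. By induction there is an $(s',t,H')$-family $(X',V')$ with overhead $K'\le\log^{C'}s$, multiplicity $D'\le s^{C'}$, and
\[
\log|X'|\le(s')^{k/(k-1)}\log^{C'}s=s\log^{O(1)}s .
\]

Let $X_1=\mathcal Z\times(X')^{[n]\times\{0,1\}}$. Both $r^2$ and $ns$ are at most $s^{1+1/k}\log^{O(1)}s$, so $X_1$ has the required size. Put $D_1=t(D')^2$, and for $(z,x)\in X_1$ define
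\begin{gather*}
U_j(x)=(H')^{-1/2}\,V'_{x_{j,0}}\otimes V'_{x_{j,1}},\\
W_{(z,x)}=\bigl(z\otimes I_{D_1};\ U_1(x)(F_1\otimes I_{D_1});\ \dots;\ U_n(x)(F_n\otimes I_{D_1})\bigr).
\end{gather*}
Here $U_j(x)$ has $tD_1$ columns and $U_j(x)^\top U_j(x)=(K')^2H'I$. The matrix $W_{(z,x)}$ is injective and has at most $(2L+2\ell^4+2T(K')^2)rD_1$ rows. For $|S|\le r/t$, the integer matrix $Y_S=(K')^2H'\sum_{j\in S}F_j^\top F_j$ satisfies
\begin{equation}\label{eq:frozen}
\|Y_S\|\le140(K')^2\Lambda/T\le\Lambda/4
\end{equation}
by \eqref{eq:norm}. Splitting $[n]$ into at most $2T$ such sets gives $\|W_{(z,x)}\|^2\le(3+T)\Lambda$.

To prove ($*$), let $A\subseteq X_1$ have measure at least $e^{-2s}$. Let $\mathcal B$ be the set of integer $t\times t$ matrices of norm at most $H'$, and write $x\to_\beta y$ if $(V'_x)^\top V'_y=\beta\otimes I_{D'}$. We apply Lemma~\ref{lem:product} with $2s$ in place of $s$ and with $m=r/t$. Its hypothesis holds because $n\le s$ and
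\[
\log|\mathcal B|=O(t^2\log^{c+3}s),\qquad n=O(t^2T\log^6s),\qquad(2s/m)\log n=O(t^2).
\]
We obtain $S,O,I$ and a set $A_0$ of measure at least $e^{-6s}$. The set $J=[n]\setminus(S\cup O)$ is large. By \eqref{eq:frozen} and Lemma~\ref{lem:top}, there are $z,z'\in A_0$ and $\beta_j\in\mathcal B$ with
\[
z^\top z'+\cF_J(\beta)=Y-Y_S .
\]
For $j\in J$, prescribe the values $\beta_j$ and $H'I_t$ in the coordinates $(j,0)$ and $(j,1)$. For $j\in O$, prescribe the value $0$ in the coordinate that belongs to $I$. Lemma~\ref{lem:product} gives $(z,x),(z',y)\in A$ with
\[
U_j(x)^\top U_j(y)=
\begin{cases}
\beta_j\otimes I_{D_1},&j\in J,\\
(K')^2H'I,&j\in S,\\
0,&j\in O.
\end{cases}
\]
In the last case one tensor factor vanishes, so the uncontrolled factor does not matter. Therefore
\[
W_{(z,x)}^\top W_{(z',y)}=\bigl(z^\top z'+\cF_J(\beta)+Y_S\bigr)\otimes I_{D_1}=Y\otimes I_{D_1},
\]
which proves ($*$).

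\medskip
\noindent\textbf{Normalization.} In both cases it remains to make $V_x^\top V_x$ scalar. Put $a=\lfloor\Lambda/(4H)\rfloor\ge1$ and $K=8K_1$, so that $\|W_x\|^2/a\le KH$. On $X=X_1\times X_1$ define
\[
V_{(x,x')}=\begin{pmatrix}
a^{-1/2}W_x\otimes I_{rD_1}\\[2pt]
\bigl(KH\cdot I-a^{-1}W_x^\top W_x\bigr)^{1/2}\otimes W_{x'}(W_{x'}^\top W_{x'})^{-1/2}
\end{pmatrix}.
\]
This matrix has $(rD_1)^2$ columns and at most $2K_1(rD_1)^2$ rows, and $V^\top V=KH\cdot I$. Put $D=(rD_1)^2/b$. Given $\beta$, let $Y=a\beta\otimes I_{r/b}$. If $W_x^\top W_y=Y\otimes I_{D_1}$ and $W_{x'}^\top W_{y'}=0$, then $V_{(x,x')}^\top V_{(y,y')}=\beta\otimes I_D$.

Let $A\subseteq X$ have measure at least $e^{-s}\ge2e^{-2s}$. Delete each $(y,x')\in A$ for which there is no $(x,x')\in A$ with $W_x^\top W_y=Y\otimes I_{D_1}$. By ($*$), applied for each fixed $x'$, the deleted set has measure less than $e^{-2s}$. By ($*$) with the zero matrix, the remaining set contains points $(y,x')$ and $(y,y')$ with $W_{x'}^\top W_{y'}=0$. Since $(y,x')$ was not deleted, there is a suitable $(x,x')\in A$. The points $(x,x')$ and $(y,y')$ are as required.
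\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:proj}]
Take an $(s,1,1)$-family from Lemma~\ref{lem:rec}, and join $x,y\in X$ when $V_x^\top V_y=0$. This defines a simple graph. The projectors onto the spaces $\im V_x$ form a projective representation of dimension at most $KD$ and ratio at most $K$. Taking $\beta=0$ shows that every independent set has measure less than $e^{-s}$. So the chromatic number, and even the fractional chromatic number, is at least $e^s$.
\end{proof}

\section{Quantum chromatic number of the orthogonality graphs}\label{sec:quantum}

We first construct POVMs, using random unitaries as in \cite{HLSW}. We then make them projective, starting from the first-success measurement used in remote state preparation \cite{BHLSW}.

\begin{lemma}\label{lem:povm}
Under the assumptions of Lemma~\ref{lem:convert}, there are POVMs $(E_{x,i})_{i\in[c]}$ on $O(\log D)$ qubits, with $c=O(K^8\log^5D)$, such that $E_{x,i}E_{y,i}=0$ for all $i$ and all adjacent $x,y$.
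\end{lemma}

\begin{proof}
After tensoring with an identity matrix, padding with zeros, and increasing $D$ by a constant factor, we may assume that the projectors $p_x$ act on $\C^D$, where $D=2^m\ge\log N$, and have rank $\tau D$ with $\tau\ge1/(2K)$. Put $M=2(m+1)$ and $\delta=\tau/(8M)$.

Let $g_1,\dots,g_h$ be independent Haar unitaries, and put
\[
R_{x,j}=g_jp_xg_j^\dagger,\qquad S_x=\frac1{h\tau}\sum_jR_{x,j}.
\]
By (T2), the quadratic form of $R_{x,j}$ at a fixed unit vector is subgaussian with mean $\tau$ and variance parameter $O(1/D)$. So the quadratic form of $S_x-I$ exceeds $\delta/2$ in absolute value with probability at most $2e^{-\Omega(hD\delta^2\tau^2)}$. Take a union bound over the $N\le e^D$ vertices and a $1/4$-net of the sphere of size $9^{2D}$. For some $h=O(\delta^{-2}\tau^{-2})$ we can thus fix the $g_j$ so that $\|S_x-I\|\le\delta$ for all $x$.

View $\C^{2D}$ as $m+1$ qubits. Choosing a qubit, and either its standard basis or its Hadamard basis, gives $M$ identifications $\omega$ of $\C^{2D}$ with $\C^D\oplus\C^D$. Every traceless Hermitian $Y$ can be written as
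\begin{equation}\label{eq:off}
Y=\sum_\omega\begin{pmatrix}0&B_\omega\\B_\omega^\dagger&0\end{pmatrix}_{\!\omega},\qquad\|B_\omega\|\le2\|Y\| .
\end{equation}
To see this, let $Y_a$ be obtained from $Y$ by taking the normalized partial trace over the first $a$ qubits and tensoring with the identity on them. Then $Y=\sum_{a=1}^{m+1}(Y_{a-1}-Y_a)$. The $a$-th term has norm at most $2\|Y\|$ and zero partial trace on qubit $a$. Its block-diagonal part in the standard basis of that qubit is therefore off-diagonal in the Hadamard basis.

Fix $x$ and omit it from the notation. Since $S$ has trace $D$, we may apply \eqref{eq:off} to $Y=I-\frac1M\sum_\omega(S\oplus S)_\omega$, which has norm at most $\delta$. The matrices $C_\omega=(M/\tau)S^{-1}B_\omega S^{-1}$ have norm at most $8M\delta/\tau=1$. Hence
\[
E_{\omega,j,j'}=\frac1{M\tau h^2}
\begin{pmatrix}R_j&R_jC_\omega R_{j'}\\R_{j'}C_\omega^\dagger R_j&R_{j'}\end{pmatrix}_{\!\omega}
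\]
is positive semidefinite. The sum of these $Mh^2=O(K^8m^5)$ matrices is $\frac1M\sum_\omega(S\oplus S)_\omega+Y=I$. The image of $E_{\omega,j,j'}$ lies in that of $(R_j\oplus R_{j'})_\omega$, and these spaces are orthogonal for adjacent vertices.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:convert}]
Keep the notation of the previous proof. Let $L=\lceil\tau^{-1}\log(c/\tau)\rceil$, so that $c(1-\tau)^L\le\tau$. On $\mathcal K=(\C^D)^{\otimes L}\otimes\C^{2D}$ consider the mutually orthogonal projectors
\[
\Pi_{x,a}=(I-p_x)^{\otimes(a-1)}\otimes p_x\otimes I,\qquad a\in[L].
\]
The orthogonal complement of their images is $\mathcal L_x=(\ker p_x)^{\otimes L}\otimes\C^{2D}$.

The operators $I\otimes E_{x,i}$ restrict to a POVM on $\mathcal L_x$. Dilate it to a projective measurement $(Q_{x,i})$ on $\mathcal L_x\oplus\mathcal N_x$. Since
\[
\dim\mathcal N_x\le c(1-\tau)^L\dim\mathcal K\le\operatorname{rank}\Pi_{x,1},
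\]
we may take $\mathcal N_x$ to be a subspace of $\im\Pi_{x,1}$. If $v\in\mathcal L_x$ is annihilated by $I\otimes E_{x,i}$, then $\langle v,Q_{x,i}v\rangle=0$, so $Q_{x,i}v=0$. Regarding $\mathcal L_x\oplus\mathcal N_x$ as a subspace of $\mathcal K\oplus\mathcal K$, we conclude that
\begin{equation}\label{eq:range}
\im Q_{x,i}\subseteq\im(I\otimes E_{x,i})\oplus\im\Pi_{x,1}.
\end{equation}

Now define a projective measurement on $\mathcal K\oplus\mathcal K$. In each summand, use the projector onto $\im\Pi_{x,1}\cap\mathcal N_x^\perp$ and the projectors $\Pi_{x,2},\dots,\Pi_{x,L}$. On $\mathcal L_x\oplus\mathcal N_x$ use the $Q_{x,i}$, and on $\mathcal N_x\oplus\mathcal L_x$ use their images under the exchange of the two summands. These $2(L+c)$ projectors sum to the identity. For adjacent $x,y$ we have $\Pi_{x,a}\Pi_{y,a}=0$, and \eqref{eq:range} gives $Q_{x,i}Q_{y,i}=0$. Thus $\chi_Q(G)\le2(L+c)=O(K^8\log^5D)$.
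\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Apply Theorem~\ref{thm:proj} with $k=\lceil1/\varepsilon\rceil$ and $s=(\log N)^{1-\varepsilon}$. Since $(1+1/k)(1-\varepsilon)<1$, the graph has at most $N$ vertices for large $N$. Add isolated vertices to reach $N$. The representation has dimension $(\log N)^{O(1)}$ and ratio $(\log\log N)^{O(1)}$, so Lemma~\ref{lem:convert} gives the bound on $\chi_Q$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:comm}]
Use the same graph with $N=2^n$. If a deterministic protocol has the same transcript on $(x,x)$ and $(y,y)$, then it has that transcript on $(x,y)$ and $(y,x)$, so $x$ and $y$ are not adjacent. The transcripts therefore color the graph properly, and the cost is at least $\log_2\chi(G)\ge n^{1-\varepsilon}$.

For the quantum protocol, the players share a maximally entangled state on the $O(\log n)$ qubits of Lemma~\ref{lem:povm}. Alice measures the POVM $(E_{x,i}^\top)_i$ and sends the outcome $i$, using $O(\log\log n)$ bits. Bob's state is then proportional to $E_{x,i}$. He measures the projector onto $\im E_{y,i}$, which accepts with probability $1$ if $x=y$ and with probability $0$ if $x$ and $y$ are adjacent.
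\end{proof}

\section{Concluding remarks}\label{sec:rmk}

Two gaps remain between Theorem~\ref{thm:main} and the strongest conceivable separation.

\paragraph{A bounded number of quantum colors.} Each coarse block in Lemma~\ref{lem:top} reduces the error only by a constant factor, so our method needs a number of blocks that grows with $r$.

\begin{question}
For every $\varepsilon>0$, are there arbitrarily large graphs with $N$ vertices, $\chi_Q(G)=O_\varepsilon(1)$ and $\chi(G)\ge\exp((\log N)^{1-\varepsilon})$?
\end{question}

\paragraph{Polynomial chromatic number.} With $k$ levels of recursion, $\log N$ exceeds our lower bound $s$ on $\log\chi$ by a factor of about $s^{1/k}$. This loss does not vanish at any fixed depth.

\begin{question}
Are there graphs with $N$ vertices, $\chi(G)=N^{\Omega(1)}$ and $\chi_Q(G)=(\log N)^{o(1)}$?
\end{question}

\begin{thebibliography}{99}\small
\bibitem{AGHS} S. Agrawal, C. Gentry, S. Halevi and A. Sahai, Discrete Gaussian leftover hash lemma over infinite domains, ASIACRYPT 2013.
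\bibitem{Avis} D. Avis, J. Hasegawa, Y. Kikuchi and Y. Sasaki, A quantum protocol to win the graph colouring game on all Hadamard graphs, \emph{IEICE Trans. Fundamentals} E89-A (2006), 1378--1381.
\bibitem{BHLSW} C. H. Bennett, P. Hayden, D. Leung, P. W. Shor and A. Winter, Remote preparation of quantum states, \emph{IEEE Trans. Inform. Theory} 51 (2005), 56--74.
\bibitem{Berinde} R. Berinde, A. Gilbert, P. Indyk, H. Karloff and M. Strauss, Combining geometry and combinatorics: a unified approach to sparse signal recovery, Allerton Conference 2008.
\bibitem{BCT} G. Brassard, R. Cleve and A. Tapp, Cost of exactly simulating quantum entanglement with classical communication, \emph{Phys. Rev. Lett.} 83 (1999), 1874--1877.
\bibitem{Briet} J. Bri\"et, H. Buhrman, D. Leung, T. Piovesan and F. Speelman, Round elimination in exact communication complexity, TQC 2015.
\bibitem{BCW} H. Buhrman, R. Cleve and A. Wigderson, Quantum vs.\ classical communication and computation, STOC 1998.
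\bibitem{Cameron} P. J. Cameron, A. Montanaro, M. W. Newman, S. Severini and A. Winter, On the quantum chromatic number of a graph, \emph{Electron. J. Combin.} 14 (2007), R81.
\bibitem{Cao} X. Cao, K. Feng, H. Huang, Y. Yang and Z. Zhang, On the quantum chromatic number of Hamming and generalized Hadamard graphs, arXiv:2510.14209.
\bibitem{Ciardo} L. Ciardo, On the quantum chromatic gap, arXiv:2503.23207.
\bibitem{CM} L. Ciardo and A. Mottet, On the quantum chromatic gap II, arXiv:2610.40571.
\bibitem{DR} D. Dubhashi and D. Ranjan, Balls and bins: a study in negative dependence, \emph{Random Structures Algorithms} 13 (1998), 99--124.
\bibitem{FR} P. Frankl and V. R\"odl, Forbidden intersections, \emph{Trans. Amer. Math. Soc.} 300 (1987), 259--286.
\bibitem{HLSW} P. Hayden, D. Leung, P. W. Shor and A. Winter, Randomizing quantum states: constructions and applications, \emph{Comm. Math. Phys.} 250 (2004), 371--391.
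\bibitem{KOH} A. Khajehnejad, S. Oymak and B. Hassibi, Subspace expanders and matrix rank minimization, arXiv:1102.3947.
\bibitem{Lalonde} O. Lalonde, Quantum colorings of spheres, arXiv:2606.10872.
\bibitem{Luo} G. Luo, X. Cao, S. Li and Y. Li, On the exact quantum chromatic number of generalized Johnson graphs, arXiv:2609.04677.
\bibitem{MR} L. Man\v cinska and D. E. Roberson, Quantum homomorphisms, \emph{J. Combin. Theory Ser. B} 118 (2016), 228--267.
\bibitem{Meckes} E. Meckes, \emph{The Random Matrix Theory of the Classical Compact Groups}, Cambridge University Press, 2019.
\bibitem{NKZ} Y. Ning, J. H. Koolen and X. Zhang, On the smallest eigenvalues and quantum chromatic numbers of Hamming graphs and generalizations, arXiv:2605.28402.
\bibitem{RM} R. Raz and P. McKenzie, Separation of the monotone NC hierarchy, \emph{Combinatorica} 19 (1999), 403--435.
\bibitem{RFP} B. Recht, M. Fazel and P. A. Parrilo, Guaranteed minimum-rank solutions of linear matrix equations via nuclear norm minimization, \emph{SIAM Rev.} 52 (2010), 471--501.
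\bibitem{TV} T. Tao and V. Vu, Inverse Littlewood--Offord theorems and the condition number of random discrete matrices, \emph{Ann. of Math.} 169 (2009), 595--632.
\bibitem{Vershynin} R. Vershynin, \emph{High-Dimensional Probability}, Cambridge University Press, 2018.
\bibitem{Zeiss} J. A. Zeiss, Optimal entanglement-assisted source coding under a balanced-difference promise, arXiv:2609.15757.
\bibitem{Zhu} X. Zhu, The fractional version of Hedetniemi's conjecture is true, \emph{European J. Combin.} 32 (2011), 1168--1175.
\end{thebibliography}

\end{document}
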